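\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,xspace,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LH}{\textsf{LevelHash}\xspace}

\title{Derandomizing Linear Sketches\\ with Constant Overhead in Space and Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Turnstile streaming algorithms are often analyzed with a fully random hash function, which is then replaced by a pseudorandom generator. Nisan's generator multiplies the space by $\log d$, where $d$ is the dimension, and makes updates slow. Kacham, Pagh, Thorup and Woodruff (FOCS 2023) avoided these losses for several particular algorithms by reworking their analyses. We show that both losses can be avoided for an arbitrary linear sketch, used as a black box. Suppose the sketch has $S$ bits and the word size is $w\ge\log d$. For any constants $c,\gamma>0$, each result below preserves the distribution of the entire sketch up to total variation distance $S^{-c}$.
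\begin{itemize}
\item The sketch can be maintained without a random oracle in $O(S+w^{1+\gamma})$ bits, with a constant factor increase in expected amortized update time.
\item The oracle can be replaced by a hash function with a seed of $O(S)$ bits, for every $S\ge w$. This is optimal. In particular, a seed of $O(\log n)$ bits fools all linear tests on $n$ bits with polynomially large modulus, up to error $1/\polylog n$.
\item With $O(S+w^{1+\gamma})$ bits, a single hash value can be computed in worst-case time $2^{O(\log^*S)}$.
\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}

A streaming algorithm has to remember its random choices, since it must treat a coordinate in the same way each time that coordinate is updated. Randomness therefore costs memory, and retrieving it costs time. Limited independence makes both costs negligible when it applies. Many analyses, however, rely on stable distributions, characteristic functions or order statistics, and are available only for fully random hash functions.

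In a turnstile stream, a vector $x\in\mathbb{Z}^d$ starts at zero and an update $(i,\Delta)$ adds $\Delta$ to $x_i$. A linear sketch keeps the sum
\begin{equation}\label{eq:sketch}
\sum_{i=1}^d x_i\, a(i,h(i)),
\end{equation}
where the column $a(i,h(i))$ is computed from a hash value $h(i)$. Suppose this sum occupies $S$ bits. Indyk~\cite{Ind06} observed that for a fixed $x$ it can be computed by a space-$S$ machine that reads $h(1),\ldots,h(d)$ once. Hence $h$ may be taken from Nisan's generator~\cite{Nis92}. The price is a seed of $O(S\log d)$ bits, which exceeds the size of the sketch, and $O(\log d)$ operations on $S$-bit strings for every update.

Kacham, Pagh, Thorup and Woodruff~\cite{KPTW23} sought derandomizations that keep the space of the original algorithm and also have fast updates. They obtained them for moment estimation and for CountSketch. In each case they identified statistics of $O(\log d)$ bits that govern correctness, and fooled these with a faster variant of Nisan's generator, HashPRG. The general question remains: \emph{does removing the random oracle from a linear sketch have to cost more than a constant factor in space or in time?} We show that it does not, for any sketch with at least $\log^{1+\gamma}d$ bits on a machine with $O(\log d)$-bit words.

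\subsection{Our Results}

Throughout, $h:[d]\to\{0,1\}^w$ and $S\ge w\ge\log d$. The sum~\eqref{eq:sketch} may live in any finite abelian group, and a column may be an arbitrary function of $i$ and $h(i)$. Section~\ref{sec:prelim} describes the model in full. Our main result is the following.

\begin{theorem}\label{thm:stream}
Fix constants $c>0$ and $0<\gamma\le1$. Consider a linear sketch that uses $S$ bits and has update time $T\ge1$ when $h$ is a random oracle. It can be simulated without the oracle in $O(S+w^{1+\gamma})$ bits. On every fixed stream of $N$ updates, the simulation takes expected time $O(NT+S+w^{1+\gamma})$, and the sketch it produces is within total variation distance $S^{-c}$ of the original sketch.
\end{theorem}

The theorem places no restriction on $d$ beyond $\log d\le w$. It rests on new hash families that fool \emph{sum tests of size $S$}. These are the maps $h\mapsto\sum_i v_i(h(i))$ into an abelian group of order at most $2^S$, with error measured in total variation distance. If only space matters, the additive term disappears and the error can be made much smaller.

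\begin{theorem}\label{thm:seed}
For every constant $c$ and all $S\ge w\ge\log d$, there is an explicit hash family with a seed of $O(S)$ bits that fools all sum tests of size $S$ with error $S^{-cS/w}+2^{-S^{0.9}}$. A hash value can be computed in $O(S)$ bits of space and $\poly(S)$ time.
\end{theorem}

A sum test can copy $S$ bits of $h$ whenever $S\le dw$, so $S-1$ seed bits are necessary even for error $1/2$. Once $S\ge w^2$, the error in Theorem~\ref{thm:seed} is smaller than any inverse polynomial in $d$.

The simulation in Theorem~\ref{thm:stream} buffers updates. When a hash value is needed immediately, we lose very little.

\begin{theorem}\label{thm:fast}
Fix constants $c>0$ and $0<\gamma\le1$. For every $1\le j\le\log^*S$, there is a hash family that fools all sum tests of size $S$ with error $S^{-c}$, uses $O((S+w^{1+\gamma})\log^{(j)}S)$ bits, and has worst-case evaluation time $2^{O(j)}$. In particular, $O(S+w^{1+\gamma})$ bits suffice for time $2^{O(\log^*S)}$.
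\end{theorem}

Here $\log^{(j)}$ is the $j$-fold iterated logarithm. For constant evaluation time and large $d$, an error that is inverse polynomial in the space is unavoidable (Remark~\ref{rem:error}).

\paragraph{Applications.}
Theorem~\ref{thm:stream} covers every estimator that is computed from a sketch with independent entries, each sampled from $O(1)$ words. It also covers sparse sketches, in which a hash value selects a bucket and a multiplier. The estimator may in addition look at the hash values of $O(S/w)$ fixed keys. We make no claim about decoders that query the oracle at locations chosen after seeing the sketch.

As an example, we recover the tail bound of Minton and Price~\cite{MP14} for CountSketch, with no additive term, in the space of the table itself and with constant expected amortized time per row (Section~\ref{sec:cs}). Outside streaming, taking $S,w=O(\log n)$ in Theorem~\ref{thm:seed} gives the following.

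\begin{corollary}\label{cor:mod}
For every constant $c$, there is an explicit generator for $X\in\{0,1\}^n$ with seed length $O(\log n)$ that fools $\sum_i a_iX_i \bmod M$ with error $\log^{-c}n$, for all $M\le n^c$ and all integers $a_i$.
\end{corollary}

\subsection{Previous Work}

\begin{figure}[t]
\centering\small
\begin{tabular}{llll}
\toprule
\textbf{Method} & \textbf{Space in bits} & \textbf{Time per hash value} & \textbf{Range}\\
\midrule
Nisan \cite{Nis92,Ind06} & $S\log d$ & $\log d$ hashes on $S$ bits & all\\
HashPRG \cite{KPTW23} & $Skd^{1/k}$ & $k$ hashes on $S$ bits & all\\
Nisan--Zuckerman \cite{NZ96} & $S$ & $\poly(S)$ & $d\le\poly(S)$\\
Kapralov et al.\ \cite{KMM20} & $S\polylog S$ & $\polylog S$ per bit & $d\le\poly(S)$\\
Fourier shapes \cite{GKM18,JW18} & $S\log^2S$ & $\poly(S)$ & all\\
\midrule
Theorem~\ref{thm:seed} & $S$ & $\poly(S)$ & all\\
Theorem~\ref{thm:fast} & $S+w^{1+\gamma}$ & $2^{O(\log^*S)}$ & all\\
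Theorem~\ref{thm:stream} & $S+w^{1+\gamma}$ & $O(1)$ expected amortized & all\\
\bottomrule
\end{tabular}
\caption{Black-box derandomizations of an $S$-bit linear sketch with error $1/\poly(S)$. Constant factors are omitted. Several of the earlier methods achieve much smaller error within the listed bounds.}
\label{fig:compare}
\end{figure}

\paragraph{Generators for space-bounded computation.}
Figure~\ref{fig:compare} lists the general methods. The generator of Nisan and Zuckerman~\cite{NZ96} has a linear seed, but its stretch is only polynomial and it is slow. Kapralov et al.~\cite{KMM20} sped it up with locally computable extractors, and their version remains in use for graph sketches~\cite{LMW26}. The applications of HashPRG in~\cite{KPTW23} do much better than its row in the figure, because there it only has to fool tests with $O(\log d)$ bits. For $F_p$ estimation with $p>2$ this gives constant worst-case update time.

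\paragraph{Generators for sums.}
Gopalan, Kane and Meka~\cite{GKM18} fool each Fourier coefficient of a sum of $n$ variables over an alphabet of size $m$ with seed length $O(\log(mn/\varepsilon)(\log\log(mn/\varepsilon))^2)$. Taking $\varepsilon=2^{-\Theta(S)}$ controls the total variation distance. Jayaram and Woodruff~\cite{JW18} turned this into a general derandomization of linear sketches, and its overhead still appears in recent samplers~\cite{WZ26}. For the tests in Corollary~\ref{cor:mod}, the best earlier seed length we know is $O(\log n(\log\log n)^2)$~\cite{GKM18}, even for constant error.

\paragraph{Fast hashing.}
Siegel~\cite{Sie04} showed that highly independent hashing of a large universe in constant time requires superlinear space. Pagh and Pagh~\cite{PP08} obtained linear space and constant time by asking only for uniformity on one fixed set of keys, with high probability. Their guarantee corresponds to a sum test that copies $S/w$ hash values. Our tests can depend on all $d$ of them. Sharing one random table among small groups of keys is the splitting trick of Dietzfelbinger and Rink~\cite{DR09}. Buffering has been used to speed up sketches in~\cite{KNPW11,AY20}.

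\subsection{Technical Overview}

\paragraph{From $d$ keys to $\poly(S)$ table entries.}
Our first hash function, \LH, assigns each key to one of $\poly(S)$ rows and to a geometrically distributed level. Every such bucket has its own function of limited independence. These ingredients are familiar from~\cite{NN93,MZ13,GKM18}. What is new is an analysis that does not need Fourier error $2^{-S}$, which a constant-time hash function cannot provide.

We replace the levels one at a time, treating the sparser levels as truly random noise with distribution $N$. We expand $\sqrt N$, rather than $N$, in the Fourier basis. Euclidean distance between square roots controls total variation distance with no dependence on the order of the group. An entropy argument shows that $\sqrt N$ is concentrated on characters of small variance, and limited independence handles those characters. A sensitivity bound lets one partition of the keys work for all characters at once.

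\paragraph{From $\poly(S)$ entries to $O(S)$ bits.}
Let $K\approx S/w$, and consider a table with $n\le K^{1.1}$ entries. We split it into random classes. By a hypercontractive inequality, the value of a test reveals only a proportional share of its $S$ bits about each class. The class can then be generated from a private seed of about that length, through a sparse matrix whose description is shared with other classes. This argument needs a constant fraction of the remaining entries as noise. The classes therefore come in $\log(n/K)$ \emph{scales} of geometrically decreasing size, and each scale costs $O(K)$ words. Iterating the reduction $n\mapsto K\log(n/K)$ gives Theorem~\ref{thm:fast}.

\paragraph{Constant update time.}
To remove the last factor, we derive the seeds of all scales from one string of $O(K)$ words. For this we build an extractor that runs in time $O(K)$. Scale $\ell$ receives only a $2^{-\ell}$ fraction of the updates, so we give it a buffer of $K2^{-\ell/2}$ updates and regenerate its seeds when the buffer is full. The total buffer space and the amortized time are then both geometric series.

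\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Logarithms are in base $2$. We write $\log^{(j)}$ for the $j$-fold iterate of $z\mapsto\max(1,\log z)$, and $\log^*S$ for the least $j$ with $\log^{(j)}S=1$. A $k$-wise independent function takes uniform and independent values on any $k$ distinct keys.

A \emph{density} on $\Sigma^n$ is a nonnegative function $\rho$ with mean $1$ under the uniform distribution, and $X\sim\rho$ denotes a sample from it. For $D\subseteq[n]$, the marginal density $\rho_D$ is obtained by averaging $\rho$ over the coordinates outside $D$.

\begin{definition}
A \emph{sum test of size $S$} on $\Sigma^n$ is a map $X\mapsto\sum_i v_i(X_i)$, where $v_i:\Sigma\to G$ and $G$ is an abelian group with $|G|\le2^S$. In a \emph{$\beta$-block sum test}, $X$ is cut into consecutive blocks of $\beta$ entries (the last one is padded), and each summand is a function of one block. A random string \emph{fools} a test with error $\varepsilon$ if the value of the test on it is within total variation distance $\varepsilon$ of its value on a uniform string.
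\end{definition}

\paragraph{Model of Computation.}
We use the Word RAM with $w$-bit words, standard arithmetic and a source of random words. The number of leading zeros of a word can be found in $O(1)$ time~\cite{FW93}.

A linear sketch with $S$ bits and update time $T$ stores~\eqref{eq:sketch} as an element of an abelian group of order at most $2^S$. Given $i$, $\Delta$ and $h(i)$, each of $O(1)$ words, it adds $\Delta\,a(i,h(i))$ in time $T$ and space $O(S)$. For a fixed stream, its state is the sum test with $v_i(u)=x_i\,a(i,u)$. Bounded integer counters fit this model after reduction by a large enough modulus. If a column is a sum of several pieces with independent randomness, each piece gets its own key. The hash values of $O(S/w)$ fixed keys can be appended to the test.

We assume that $S$ exceeds a large constant, increasing it if necessary. We also assume $S<dw$, since otherwise we can store all of $h$. Hence $\log S\le2w$, and $w$ is large as well.

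\paragraph{Tables.}
The fast constructions work over $\F=\F_p$, for a prime $p=2^{\Theta(w)}$ that is fixed in advance. The constant in the exponent is chosen last. A uniform element of $\F$ reduced modulo $q$ can be made exactly uniform by a random correction that changes it with probability at most $q/p$. Independent corrections preserve $k$-wise independence. We will reduce $2^{O(w)}$ values by moduli of size $2^{O(w)}$, with constants that do not depend on $p$. We therefore treat all such residues as exactly uniform, at a total cost that is negligible for large $p$.

A \emph{table} is an array of independent uniform elements of $\F$. A \emph{table scheme} has $O(1)$ independent tables. Given a key, it reads one entry from each table, in a fixed order, and outputs a value in $O(1)$ time. An address may depend on the key and on the entries read earlier. We use the following observation repeatedly:
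\begin{equation}\label{eq:fix}
\parbox{0.85\linewidth}{\emph{If all tables but one are fixed, then a sum test on the outputs of the scheme is a sum test, in the same group, on the entries of the remaining table.}}
\end{equation}
To see this, collect the summands according to the address that they read in that table.

Finally, Theorem~\ref{thm:seed} uses the following generator.

\begin{theorem}[Nisan and Zuckerman \cite{NZ96}]\label{thm:nz}
For every constant $C$, there is a generator with a seed of $O(S)$ bits and $S^C$ output bits that fools read-once branching programs of width $2^{CS}$ with error $2^{-S^{0.9}}$. It runs in space $O(S)$ and time $\poly(S)$.
\end{theorem}

\section{\texorpdfstring{\LH}{LevelHash}}\label{sec:level}

In this section we reduce the randomness from $d$ hash values to $\poly(S)$ functions of limited independence. We then prove Theorem~\ref{thm:seed}.

\subsection{\texorpdfstring{\LH}{LevelHash} Construction}

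Let $1\le r\le S$ be an integer. Put $\lambda=\lceil\log d\rceil\le S$, and let $t$ be the power of two with $2S^{42}\le t<4S^{42}$. Draw the following functions independently, each from a $6r$-wise independent family:
\[
g:[d]\to[t],\qquad g_y:[d]\to\{0,1\}^\lambda,\qquad f_{y,\ell}:[d]\to\{0,1\}^w
\qquad(y\in[t],\ 0\le\ell\le\lambda).
\]
The \emph{row} of a key $i$ is $y=g(i)$. Its \emph{level} $\ell$ is the number of leading zeros of $g_y(i)$, so the level is at least $\ell$ with probability $2^{-\ell}$. Keys with the same row and level form a \emph{bucket}. We set $h(i)=f_{y,\ell}(i)$.

\begin{theorem}\label{thm:level}
\LH fools all sum tests of size $S$ with error $S^{45-r}$.
\end{theorem}

\subsection{\texorpdfstring{\LH}{LevelHash} Analysis}

Fix a sum test with group $G$, and let $Z_i=v_i(u_i)$ for independent uniform $u_i$. For a character $\chi$ of $G$ and a set $A\subseteq[d]$, define
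\[
\sigma_i(\chi)^2=\Var\chi(Z_i),\qquad V_A(\chi)=\sum_{i\in A}\sigma_i(\chi)^2,\qquad V=V_{[d]}.
\]
The quantity $V$ is the total variance of~\cite{GKM18}. If $Z_i'$ is an independent copy of $Z_i$, then $\sigma_i(\chi)^2=\frac12\E|1-\chi(Z_i-Z_i')|^2$. It follows that $\sigma_i(\chi\chi')\le\sigma_i(\chi)+\sigma_i(\chi')$. Also $\sigma_i(\chi^{-1})=\sigma_i(\chi)\le1$.

Norms of functions on $G$ refer to counting measure, and $*$ denotes convolution. Put $(\tau_z\psi)(u)=\psi(u-z)$. We expand $\psi=\sum_\chi\widehat\psi(\chi)e_\chi$ in the orthonormal basis $e_\chi=\overline\chi/\sqrt{|G|}$, which satisfies $\tau_ze_\chi=\chi(z)e_\chi$.

The first lemma says that the square root of a distribution is concentrated on characters of small variance.

\begin{lemma}\label{lem:entropy}
If $N$ is the distribution of $Z=\sum_{i\in A}Z_i$, then $\sum_\chi\bigl|\widehat{\sqrt N}(\chi)\bigr|^2\,V_A(\chi)\le S$.
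\end{lemma}
\begin{proof}
For $i\in A$, let $N_{-i}$ be the distribution of $Z-Z_i$. Then
\begin{align*}
\sum_\chi\bigl|\widehat{\sqrt N}(\chi)\bigr|^2\sigma_i(\chi)^2
&=\tfrac12\E\bigl\|\sqrt{\tau_{Z_i}N}-\sqrt{\tau_{Z_i'}N}\bigr\|_2^2
\le\tfrac12\E\bigl\|\sqrt{\tau_{Z_i}N_{-i}}-\sqrt{\tau_{Z_i'}N_{-i}}\bigr\|_2^2\\
&\le\E\bigl\|\sqrt{\tau_{Z_i}N_{-i}}-\sqrt N\bigr\|_2^2\le I(Z_i;Z).
\end{align*}
The equality is Parseval's identity. The first inequality holds because adding independent noise does not increase Hellinger distance. The second holds because the variance of a random vector is at most its mean squared distance from any fixed vector. The third uses $\|\sqrt P-\sqrt Q\|_2^2\le\mathrm{KL}(P\|Q)$, with information measured in nats. Since the $Z_i$ are independent, $\sum_iI(Z_i;Z)\le H(Z)\le S$.
\end{proof}

The next lemma bounds total sensitivity. Bounds of this kind, and pigeonhole arguments on subset products, are used to sparsify codes and Cayley graphs~\cite{KPS24,BKLM25}.

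\begin{lemma}\label{lem:sens}
For every $W>0$, we have $\sum_i\max\{\sigma_i(\chi)^2:V(\chi)\le W\}\le(S+1)^3W\le2S^3W$.
\end{lemma}
\begin{proof}
Let $\chi_i$ attain the $i$-th maximum $s_i$, and put $m=S+1$. Suppose $s=\sum_is_i>m^3W$. Draw $i_1,\ldots,i_m$ independently with probabilities $s_i/s$. For $a\ne b$, the expectation of $\sigma_{i_a}(\chi_{i_b})^2/s_{i_a}$ is at most $W/s$. So for some outcome these ratios have sum less than $1/m$. By Cauchy--Schwarz, every $a$ then satisfies
\[
\sum_{b\ne a}\sigma_{i_a}(\chi_{i_b})<\sqrt{s_{i_a}}=\sigma_{i_a}(\chi_{i_a}).
\]
There are fewer than $2^m$ characters, so two subsets of $[m]$ give the same product of the $\chi_{i_b}$. Hence some $\chi_{i_a}$ is a product of the others with exponents in $\{-1,0,1\}$. This contradicts the triangle inequality for $\sigma_{i_a}$.
\end{proof}

Gopalan, Kane and Meka~\cite{GKM18} showed that limited independence fools products of small total variance. We need a version that approximates the product in mean square. Call a function \emph{$k$-local} if it is a sum of functions that each depend on at most $k$ variables.

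\begin{lemma}\label{lem:local}
Let $\eta>0$ be smaller than an absolute constant. Let $Y_i=Y_i(u_i)$ be complex functions of modulus one. Suppose that after at most $r$ of them are removed, their variances under uniform $u_i$ sum to at most $\eta$. Then there is a $3r$-local function $P$ such that, under every $6r$-wise independent distribution of the $u_i$,
\[
\Bigl(\E\Bigl|\prod_iY_i-P\Bigr|^2\Bigr)^{1/2}\le\eta^{r/32}.
\]
\end{lemma}
\begin{proof}
It suffices to approximate the product of the remaining factors by a $2r$-local function, and then multiply by the removed factors. After multiplying by constant phases, assume that each $\E Y_i$ is real and nonnegative. Write $Y_i=e^{\mathrm{i}\theta_i}$ with $|\theta_i|\le\pi$. Then $\E\sin\theta_i=0$ and $\E\theta_i^2\le\frac{\pi^2}2(1-\E Y_i)\le5\Var Y_i$. Put $\alpha=\eta^{1/4}$, and call $i$ \emph{large} if $|\theta_i|>\alpha$. We have
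\[
\prod_iY_i=e^{\mathrm{i}\Theta}\prod_i(1+b_i),\qquad
\Theta=\sum_i\theta_i\mathbf 1[i\text{ is not large}],\qquad b_i=(Y_i-1)\mathbf 1[i\text{ is large}].
\]
In this proof $\|\cdot\|_q$ denotes the $q$-th moment norm.

The $i$-th summand of $\Theta$ differs from $\sin\theta_i$ by at most $\theta_i^2/\alpha$, so $|\E\Theta|\le5\alpha^3$. The summands are bounded by $\alpha$ and have total variance at most $5\alpha^4$. The moment of order $4r$ is the same as under full independence, so Bernstein's inequality gives $\|\Theta\|_{4r}=O(r\alpha)$. Let $P_1=\sum_{j<r}(\mathrm{i}\Theta)^j/j!$. Since $|e^{\mathrm{i}\Theta}-P_1|\le|\Theta|^r/r!$, we obtain $\|e^{\mathrm{i}\Theta}-P_1\|_4\le(C\alpha)^r$ for an absolute constant $C$. In particular $\|P_1\|_4\le2$.

Let $P_2$ consist of the terms of degree less than $r$ in the expansion of $\prod_i(1+b_i)$, and let $\nu$ be the number of large indices. The two expressions agree if $\nu<r$. Otherwise $\binom\nu j\le\binom\nu r\binom rj$ for $j\le r$, and they differ by at most
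\[
1+\sum_{j<r}2^j\binom\nu j\le3^r\binom\nu r.
\]
The probabilities of being large sum to at most $5\alpha^2$, and a set of size $j$ is the union of at most $16^j$ quadruples of sets. Therefore $\E\binom\nu r^4\le\sum_{j=r}^{4r}(80\alpha^2)^j\le\alpha^r$.

The product $P_1P_2$ is $2r$-local. Since $|\prod_i(1+b_i)|=1$, H\"older's inequality bounds its error in $\|\cdot\|_2$ by $(C\alpha)^r+2\cdot3^r\alpha^{r/4}\le\alpha^{r/8}$.
\end{proof}

For each level $\ell$, let $\Gamma_\ell=\{\chi:V(\chi)\le2^\ell S^6\}$. Since $V\le d$, the set $\Gamma_\lambda$ contains all characters. For the analysis only, give each key an independent uniform color in $[r]$. Let $A_{\ell,j}$ be the set of keys of color $j$ whose level is greater than $\ell$.

\begin{lemma}\label{lem:partition}
Except with probability $O(S^{43-r})$ over $g$, the functions $g_y$ and the colors, the following hold for every $\ell$.
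\begin{enumerate}
\item[(a)] Every bucket $B$ of level $\ell$ has a subset $B'$ with $|B\setminus B'|\le r$ such that $V_{B'}(\chi)\le S^{-32}$ for all $\chi\in\Gamma_\ell$.
\item[(b)] $V_{A_{\ell,j}}(\chi)\ge S^5/4$ for all $j\in[r]$ and $\chi\notin\Gamma_\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider weights $s_i\ge0$ and a random set $B$ that contains any given $r+1$ distinct keys with probability at most $q^{r+1}$. Let $\eta_B$ be the weight of $B$ without its $r$ heaviest keys. Choosing keys one at a time shows that the sum of $s_{i_0}\cdots s_{i_r}$ over ordered tuples of distinct keys of $B$ is at least $\eta_B^{r+1}$. Hence $\E\eta_B^{r+1}\le(q\sum_is_i)^{r+1}$, and
\begin{equation}\label{eq:scatter}
q\sum_is_i\le S^{-33}\quad\Longrightarrow\quad\Pr[\eta_B>S^{-32}]\le S^{-r}.
\end{equation}

For (a), take $s_i=\max_{\chi\in\Gamma_\ell}\sigma_i(\chi)^2$ and $q=2^{-\ell}/t$. Lemma~\ref{lem:sens} gives $q\sum_is_i\le2S^9/t\le S^{-33}$. Now apply~\eqref{eq:scatter} to each of the $O(S^{43})$ buckets.

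For (b), we may assume that some character lies outside $\Gamma_0$. Take $s_i=\max_{\chi\notin\Gamma_0}\sigma_i(\chi)^2/V(\chi)$, which is at most $S^{-6}$. Applying Lemma~\ref{lem:sens} to each of the at most $S$ dyadic ranges of $V$ gives $\sum_is_i\le4S^4$. Use~\eqref{eq:scatter} with $q=1/t$. Except with probability $tS^{-r}$, every row has weight at most $S^{-32}+rS^{-6}\le2S^{-5}$. Fix such a $g$. For every $\chi\notin\Gamma_0$, no row carries more than a $2S^{-5}$ fraction of $V(\chi)$.

Now fix $\ell<\lambda$, $j$ and $\chi\notin\Gamma_\ell$. Write $V_{A_{\ell,j}}(\chi)=\sum_yW_y$, where $W_y$ is the contribution of row $y$. These contributions are independent, and their total mean is $\mu=2^{-\ell-1}V(\chi)/r\ge S^5/2$. Pairwise independence within a row gives $\E W_y^2\le\E W_y+(\E W_y)^2$. Thus
\[
\sum_y\E W_y^2\le\mu+2S^{-5}\mu^2\le4S^{-5}\mu^2.
\]
The exponential moment method, with $e^{-z}\le1-z+z^2/2$ for $z\ge0$, yields
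\[
\Pr\Bigl[\sum_yW_y<\mu/2\Bigr]\le\exp\Bigl(-\frac{\mu^2}{8\sum_y\E W_y^2}\Bigr)\le e^{-S^5/32}.
\]
A union bound over the at most $S^22^S$ triples $(\ell,j,\chi)$ costs less than $S^{-r}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
Fix rows, levels and colors that satisfy Lemma~\ref{lem:partition}. For a bucket $B$, let $\mu_B$ and $\mu_B'$ be the distributions of $Z_B=\sum_{i\in B}v_i(h(i))$ under a fully random $h$ and under \LH. In both cases different buckets are independent.

Suppose $B$ has level $\ell$, $\|\psi\|_2\le1$, and $\widehat\psi$ is supported on $\Gamma_\ell$. We claim that
\begin{equation}\label{eq:bucket}
\bigl\|(\mu_B'-\mu_B)*|\psi|^2\bigr\|_1\le6S^{-r}.
\end{equation}
For each $\chi\in\Gamma_\ell$, property (a) and Lemma~\ref{lem:local} give a $3r$-local approximation $P_\chi$ to $\chi(Z_B)$ with error $S^{-r}$. Consider the random functions
\[
\phi=\tau_{Z_B}\psi=\sum_\chi\widehat\psi(\chi)\chi(Z_B)e_\chi,\qquad
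\widetilde\phi=\sum_\chi\widehat\psi(\chi)P_\chi e_\chi.
\]
Under either distribution of $h$, Parseval's identity gives $\E\|\phi-\widetilde\phi\|_2^2\le S^{-2r}$. By Cauchy--Schwarz,
\[
\E\bigl\||\phi|^2-|\widetilde\phi|^2\bigr\|_1\le\E\Bigl[\|\phi-\widetilde\phi\|_2\bigl(2+\|\phi-\widetilde\phi\|_2\bigr)\Bigr]\le3S^{-r}.
\]
At each point of $G$, the value of $|\widetilde\phi|^2$ is $6r$-local, so its expectation is the same under both distributions. The two expectations of $|\phi|^2$ are $\mu_B*|\psi|^2$ and $\mu_B'*|\psi|^2$. This proves~\eqref{eq:bucket}.

We now pass from a fully random $h$ to \LH one level at a time, in the order $\ell=0,\ldots,\lambda$. Let $D$ be the difference of the two distributions of the sum over level $\ell$. Let $N_j$ be the distribution of the sum over $A_{\ell,j}$, whose hash values are still fully random. Convolution with a distribution does not increase $\|\cdot\|_1$, so this step costs at most $\|D*N_1*\cdots*N_r\|_1$.

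Let $\psi_j$ be the projection of $\sqrt{N_j}$ onto the characters in $\Gamma_\ell$. Property (b) and Lemma~\ref{lem:entropy} give $\|\sqrt{N_j}-\psi_j\|_2^2\le4S^{-4}$. Hence $E_j=N_j-|\psi_j|^2$ satisfies $\|E_j\|_1\le4S^{-2}\le1/S$. Expand
\[
N_1*\cdots*N_r=E_1*\cdots*E_r+\sum_{j=1}^rE_1*\cdots*E_{j-1}*|\psi_j|^2*N_{j+1}*\cdots*N_r.
\]
Applying~\eqref{eq:bucket} to the $t$ buckets of level $\ell$ in turn gives $\|D*|\psi_j|^2\|_1\le6tS^{-r}$. Since $\|D\|_1\le2$, the step costs at most $(2+6rt)S^{-r}$. Summing over the levels and adding the failure probability of Lemma~\ref{lem:partition}, the error is $O(S^{44-r})\le S^{45-r}$.
\end{proof}

\subsection{Optimal Seed Length}

\begin{proof}[Proof of Theorem~\ref{thm:seed}]
Use \LH with $r=\lceil cS/w\rceil+45$, which is at most $S$ because $w$ is large. Implement its functions as random polynomials of degree less than $6r$ over a field of characteristic two with $2^{O(w)}$ elements. Each description has $O(rw)=O(S)$ bits. Store $g$ explicitly.

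For fixed $g$, a branching program can evaluate the test by reading the descriptions of $g_y,f_{y,0},\ldots,f_{y,\lambda}$ for $y=1,\ldots,t$ in turn. It remembers the partial sum, the current $g_y$ and the current $f_{y,\ell}$. So it has width $2^{O(S)}$ and length $\poly(S)$, and it may accept any subset of $G$. We generate these descriptions with Theorem~\ref{thm:nz}. To compute $h(i)$, run the generator once to find $g_y$ and once more to find $f_{y,\ell}$.
\end{proof}

\section{Compressing the Tables}\label{sec:compress}

For constant $r$, \LH is a table scheme with tables of size $\poly(S)$. The following lemma shrinks a table while keeping constant access time.

\begin{lemma}\label{lem:compress}
For every constant $c$ there is a constant $C$ such that the following holds for all large $K$ with $K^C\le p$. Let $K\le n\le K^{1.1}$ and $K^{0.2}\le\beta\le K^{0.25}$. There is a table scheme whose output $X\in\F^n$ fools all $\beta$-block sum tests of size $K\log p$ with error $K^{-c}$. Its tables are of two kinds.
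\begin{enumerate}
\item The \emph{auxiliary} tables have $O(K^{0.95})$ entries.
\item The \emph{main} tables together form an array of at most $CK(2+\log(n/K))$ entries, arranged in blocks of length $\beta'$, where $\beta\le\beta'\le\beta\log^3K$. Once the auxiliary tables are fixed, each block of $X$ depends on only one block of this array.
\end{enumerate}
\end{lemma}

\subsection{Construction}\label{sec:construction}

From now on $r\ge32$ denotes a large constant that depends on $c$. Put
\[
b=\beta\lceil\log K\rceil^2,\qquad m=\lceil96K/b\rceil,\qquad\Lambda=\lceil\log(n/K)\rceil,\qquad Q=\lceil K^{0.7}\rceil.
\]
Divide $[rb]$ into $r$ segments of length $b$. A \emph{random sparse row} in $\F^{rb}$ is obtained by choosing a uniform position in each segment, placing an independent uniform coefficient there, and setting the other entries to zero. A \emph{random sparse matrix} has independent rows of this kind.

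The output has $\lceil n/\beta\rceil\le2K^{0.9}$ blocks. The scheme uses the following tables.
\begin{itemize}
\item \emph{Labels.} One auxiliary table gives each block an independent label $(\ell,y)$. Here $y$ is uniform in $[m]$, and the \emph{scale} $\ell$ is the number of leading zeros of an independent uniform $\Lambda$-bit string. Blocks with the same label form a \emph{class}.
\item \emph{Shared randomness.} A further $r$ auxiliary tables give each block independent uniform \emph{slots} $q_1,\ldots,q_r\in[Q]$. Uniform arrays $O_1,\ldots,O_r:[Q]\times[\beta]\to\F^{2r+1}$ are stored as $r(2r+1)$ auxiliary tables. If entry $i$ has offset $o$ in this block, we read the vector $\sum_jO_j[q_j,o]$ as the positions and coefficients of a sparse row $A_i$, together with a shift $\xi_i\in\F$.
\item \emph{Private seeds.} Each of the $(\Lambda+1)m$ classes has a uniform vector $U\in\F^{rb}$. These vectors are the blocks of the main array, so $\beta'=rb$. Their $j$-th segments form the $j$-th main table.
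\end{itemize}
The output is
\[
X_i=\xi_i+A_iU,
\]
where $U$ is the private seed of the class that contains $i$. This reads one entry of each table and takes $O(1)$ time. Each scale has $rmb\le97rK$ main entries. All claims of Lemma~\ref{lem:compress} other than the error bound follow.

\subsection{Analysis}

We first show that a random marginal of a bounded density is much flatter than the density itself. The proof is a hypercontractive inequality for the erasure channel; see~\cite{NW16} for the binary case.

\begin{lemma}\label{lem:marginal}
Let $\rho\le|\Sigma|^a$ be a density on $\Sigma^n$, and let $X\sim\rho$. Let $D$ contain each coordinate independently with probability $\theta$, independently of $X$. If $1<\kappa\le|\Sigma|$ and $z\ge8\kappa\theta a$, then
\[
\Pr\bigl[\rho_D(X)>|\Sigma|^z\bigr]\le\kappa^{-z/2}.
\]
\end{lemma}
\begin{proof}
The event is impossible if $\theta=0$. It is also impossible if $2\kappa\theta>1$, since then $z\ge a$. Otherwise put $s=\log_{|\Sigma|}\kappa$ and $s'=2\kappa\theta s$, so that $0<s'\le s\le1$. Let $\varphi_s(y)=y^{1+s}-1-(1+s)(y-1)$. For $0<y\le|\Sigma|$ we have $y^{s-s'}\le\kappa$, and hence
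\[
\theta\varphi_s''(y)=\theta s(1+s)y^{s-1}\le s'y^{s'-1}\le\varphi_{s'}''(y).
\]
Both functions and their first derivatives vanish at $1$, so $\theta\varphi_s\le\varphi_{s'}$ on $[0,|\Sigma|]$. Every density $f$ on $\Sigma$ takes values in this interval. Therefore
\[
(1-\theta)+\theta\E f^{1+s}=1+\theta\E\varphi_s(f)\le1+\E\varphi_{s'}(f)=\E f^{1+s'}\le\bigl(\E f^{1+s'}\bigr)^{\frac{1+s}{1+s'}}.
\]
Consider the operator that keeps $f$ with probability $\theta$ and replaces it by its mean otherwise. The inequality says that it has norm at most one from $L^{1+s'}(\Sigma)$ to $L^{1+s}(\Sigma\times\{0,1\})$. Since $s'\le s$, Minkowski's integral inequality gives the same bound for its tensor powers. Thus, with $x$ uniform,
\[
\E_{D,X}\rho_D(X)^s=\E_{D,x}\rho_D(x)^{1+s}\le\bigl(\E_x\rho(x)^{1+s'}\bigr)^{\frac{1+s}{1+s'}}\le|\Sigma|^{2as'}\le|\Sigma|^{sz/2}.
\]
Markov's inequality bounds the probability by $|\Sigma|^{-sz/2}=\kappa^{-z/2}$.
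\end{proof}

We record the case $\Sigma=\F^\beta$, $a=3K/\beta$, $z=b/(2\beta)$ and $\kappa=2$. If $\rho\le p^{3K}$ and $D$ contains each block independently with probability $\theta\le1/m$, then
\begin{equation}\label{eq:share}
\Pr\bigl[\rho_D(X)>p^{b/2}\bigr]\le2^{-b/(4\beta)}=K^{-\omega(1)}.
\end{equation}

Next we show that a short private seed suffices to average such a marginal. The lemma is a soft covering statement in the sense of Wyner~\cite{Wyn75}. It can also be seen as a sparse analogue of the Goldreich--Wigderson extractor~\cite{GW97}. Its bound does not depend on the number of rows.

\begin{lemma}\label{lem:sparse}
Suppose $r\ge32$ and $p\ge(rb)^r$. Let $\rho$ be a density on $\F^k$, let $A$ be a random sparse $k\times rb$ matrix, and let $\xi\in\F^k$ and $U\in\F^{rb}$ be uniform, all independent. Put $\Phi(A,\xi)=\E_U\rho(\xi+AU)$. Then
\[
\tfrac12\E_{A,\xi}|\Phi-1|\le3b^{-r/32}+\Pr_{X\sim\rho}\bigl[\rho(X)>p^{b/2}\bigr].
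\]
\end{lemma}
\begin{proof}
Remove the mass of $\rho$ at the points where $\rho>p^{b/2}$, and spread it uniformly. Since $\xi+AU$ is uniform, this changes the left side by at most the mass that was moved. It therefore suffices to prove the bound $3b^{-r/32}$ when $\rho\le p^b$.

Consider the experiment in which $X\sim\rho$, $A$ and $U$ are independent, and $\xi=X-AU$. We write $\E^*$ for expectations in this experiment. In it, $(A,\xi)$ has density $\Phi$ with respect to its original distribution.

For $J\subseteq[rb]$, let $D(J)$ be the set of rows whose $r$ positions all lie in $J$. Let $\mathcal E$ be the event that $\rho_{D(J)}(X)\le p^{|J|/2}$ for all $J$. This condition is automatic if $J=\emptyset$ or $|J|\ge2b$. For a fixed $J$ of size $1\le j<2b$, rows belong to $D(J)$ independently, with probability $\theta\le(j/rb)^r$ by the AM--GM inequality. Apply Lemma~\ref{lem:marginal} with $\Sigma=\F$, $a=b$, $z=j/2$ and $\kappa=(rb/j)^{r-1}$. This is allowed because $\kappa\le p$ and $8\kappa\theta b\le8j/r\le j/2$. There are at most $(erb/j)^j\le(rb/j)^{2j}$ sets of size $j$, so $\mathcal E$ fails with probability at most
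\[
\sum_{1\le j<2b}(j/rb)^{j(r-9)/4}\le2b\,(rb)^{-r/8}\le\delta,\qquad\text{where }\delta=(rb)^{-r/16}.
\]
Here we used that $(j/rb)^j$ is decreasing in $j$ in this range.

We have $\Phi=\E_{U'}\rho(X+A(U'-U))$ for an independent uniform $U'$. Fix $X$, $U$, $U'$ and the positions in $A$, and let $J$ be the set of coordinates on which $U$ and $U'$ agree. Over the random coefficients of $A$, the vector $A(U'-U)$ is zero on $D(J)$ and uniform elsewhere. The average of $\rho(X+A(U'-U))$ is thus $\rho_{D(J)}(X)$. A given $J$ occurs with probability at most $p^{-|J|}$, and $\mathcal E$ depends only on $X$ and the positions. Hence
\[
{\E}^*[\mathbf 1_{\mathcal E}\Phi]\le\sum_Jp^{-|J|/2}=(1+p^{-1/2})^{rb}\le1+\delta.
\]
Also $\E^*[1/\Phi]\le1$, so $\E^*[\mathbf 1_{\mathcal E}(\Phi+1/\Phi-2)]\le3\delta$. Since $(1-1/\Phi)_+^2\le\Phi+1/\Phi-2$, we conclude that
\[
\tfrac12\E|\Phi-1|=\E(\Phi-1)_+={\E}^*(1-1/\Phi)_+\le\delta+\sqrt{3\delta}\le3b^{-r/32}.\qedhere
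\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compress}]
A class of scale $\ell$ has at most $2^{-\ell}(n/K)\,b/(48\beta)$ blocks in expectation. By Chernoff bounds, except with probability $K^{-\omega(1)}$, every class has at most $K^{0.2}$ blocks and every class of scale $\Lambda$ has at most $b/2$ entries. Given this, except with probability $K\cdot K^{-r/2}$, every block has an index $j$ such that no other block in its class has the same $j$-th slot. Call the labels and slots \emph{good} if all these conditions hold, and fix good labels and slots.

Within a class, each entry now reads a cell of some $O_j$ that no other entry of the class reads. So the rows $A_i$ and shifts $\xi_i$ of any single class have the distribution required by Lemma~\ref{lem:sparse}.

Start with a uniform $X$, and replace the classes by their generated values one at a time, in lexicographic order of their labels. Consider the step for a class $B$. Let the \emph{pool} consist of $B$ and all later classes. Given $O=(O_1,\ldots,O_r)$, the partial sum of the test over the earlier classes is independent of its partial sum over the pool. It therefore suffices to bound the change in the distribution of the latter given $O$, on average over $O$.

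Let $\mu$ be the distribution of the sum over the pool when the pool is uniform. Let $\rho^v\le1/\mu(v)$ be the density of the pool conditioned on the sum being $v$. These objects depend only on the set of blocks in the pool. By Bayes' rule, if the entries of $B$ are set to $x$ and the rest of the pool is uniform, then the sum is $v$ with probability $\mu(v)\rho^v_B(x)$. By Lemma~\ref{lem:sparse}, the step costs at most
\[
\tfrac12\E_{v\sim\mu}\ \E_{A,\xi}\Bigl|\E_U\rho_B^v(\xi+AU)-1\Bigr|
\le3b^{-r/32}+\E_{v\sim\mu}\ \Pr_{X\sim\rho^v}\bigl[\rho^v_B(X)>p^{b/2}\bigr].
\]

If $B$ has scale $\Lambda$, the last term is zero, since $B$ has at most $b/2$ entries. If $B$ has scale $\ell<\Lambda$, we bound the average of this nonnegative term over all labels, good or not. A block receives the label of $B$ with probability $2^{-\ell-1}/m$, and it lies in the pool with probability at least $2^{-\ell-1}$. Given the pool, $B$ thus contains each of its blocks independently with the same probability $\theta\le1/m$. The group has order at most $p^K$, so the values $v$ with $\mu(v)<p^{-3K}$ have total mass at most $p^{-2K}$. For all other $v$ we can apply~\eqref{eq:share}. The average is therefore $K^{-\omega(1)}$.

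There are at most $K$ classes, so the total error is at most $3Kb^{-r/32}+K^{1-r/2}+K^{-\omega(1)}$. As $b\ge K^{0.2}$, this is at most $K^{-c}$ when $r$ is a large enough constant.
\end{proof}

\subsection{Wrap-up}

For the rest of the paper put $K=\lceil S/w+w^\gamma\rceil$. Then $Kw=O(S+w^{1+\gamma})$, $S\le K\log p$ and $S\le K^{1+1/\gamma}$. So the error of Lemma~\ref{lem:compress} can be made smaller than any fixed negative power of $S$.

\begin{lemma}\label{lem:small}
For every constant $c$, there is a table scheme for $h$ that fools all sum tests of size $S$ with error $S^{-c}$ and whose tables have at most $K^{1.1}$ entries each.
\end{lemma}
\begin{proof}
Implement \LH with parameter $\lceil c\rceil+46$, using random polynomials over $\F$. With separate tables for the different coefficients, this is a table scheme whose tables have at most $S^{44}=K^{O(1)}$ entries.

If a table has $n>K^{1.1}$ entries, replace it by the scheme of Lemma~\ref{lem:compress}, with $K'=\lceil n^{1/1.1}\rceil\ge K$ in place of $K$ and with $\beta=\lceil(K')^{0.2}\rceil$. Every sum test is a $\beta$-block sum test, so by~\eqref{eq:fix} we can arrange that this adds at most $S^{-c-1}$ to the error. The result is again a table scheme, and the new tables have $O(K'\log K')\le n^{0.95}$ entries. A constant number of replacements brings all tables down to $K^{1.1}$ entries.
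\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Start from Lemma~\ref{lem:small} with error $S^{-c-1}$. By~\eqref{eq:fix}, we may replace its $O(1)$ tables one at a time.

Use Lemma~\ref{lem:compress} with error at most $S^{-c-1}$, and choose a constant $C'\ge1$ with $C(3+\log C')\le C'$. Apply the lemma to the table, with $\beta=\lceil K^{0.2}\rceil$. For fixed auxiliary tables, the test becomes a $\beta'$-block sum test on the main array. We can therefore apply the lemma to this entire array, with block length $\beta'$, and continue in the same way. Stop after $j$ applications, or as soon as the array has at most $C'K$ entries. We store the last array and all auxiliary tables.

If an array has at most $C'Kz$ entries, where $z\ge1$, then the next has at most $C'K\max(1,\log z)$. So the sizes never increase, and the last array has at most $C'K\log^{(j)}S$ entries. The block lengths stay below $2K^{0.2}(\log K)^{3\log^*S}\le K^{0.25}$, so every application is valid. The auxiliary tables have $O(jK^{0.95})=O(K)$ entries in total. The error is $O(jS^{-c-1})\le S^{-c}$. Reading an entry of one array takes $O(1)$ time and $r$ reads of the next array, so an evaluation takes time $O(r^j)$.
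\end{proof}

\begin{remark}\label{rem:error}
A counting argument in the spirit of~\cite{Sie04} limits the error of any fast hash function. Suppose an evaluation makes $k$ probes into a memory of $s$ words. There are at most $s^k$ probe sequences, so $k+1$ independent uniform keys all have the same sequence with probability at least $s^{-k^2}$. In that case their hash values are determined by the keys and the $k$ words read, so they lie in a set of at most $2^{kw}$ tuples that depends only on the keys. For a fully random function this has probability at most $2^{-w}+(k+1)^2/d$. Hence some sum test of size $(k+1)w$ has error at least $s^{-k^2}-O(k^2/d)$.
\end{remark}

\section{Constant Amortized Update Time}\label{sec:amortized}

We now apply Lemma~\ref{lem:compress} just once to each table of Lemma~\ref{lem:small}, and we do not store the resulting main array. Throughout this section $\beta=\lceil K^{0.2}\rceil$, and $b,m,r,\Lambda$ are as in Section~\ref{sec:construction}. Recall that each scale has $rmb=O(K)$ main entries.

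\subsection{A Linear-Time Extractor}

The extractor follows the block-source method of~\cite{NZ96}. Lemma~\ref{lem:sparse} takes the place of universal hashing.

\begin{lemma}\label{lem:ext}
There is a function $\Ext(R,Y)\in\F^{rmb}$, with $R\in\F^{8rmb}$ and a random seed $Y$ of $O(K^{0.8})$ words, that can be computed in time $O(K)$ and has the following property. If $R$ is independent of $Y$ and has density at most $p^{2K}$, then $\Ext(R,Y)$ is within total variation distance $3Kb^{-r/32}+K^{-\omega(1)}$ of uniform.
\end{lemma}
\begin{proof}
Cut $R$ into blocks of length $\beta$. The seed consists of an independent uniform label in $[2m]$ for each block, a random sparse $2rb\times rb$ matrix $A$, and a uniform vector $U_m\in\F^{rb}$. For $j\in[m]$, let $B_j$ be the set of entries in blocks with label $j$. It has $4rb$ entries in expectation. By Chernoff bounds, every $B_j$ has at least $2rb$ entries except with probability $K^{-\omega(1)}$. Let $R_j$ consist of the first $2rb$ entries of $R$ in $B_j$, padded with zeros if there are too few. For $j=m,\ldots,1$, compute
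\[
(U_{j-1},W_j)=R_j-AU_j,\qquad U_{j-1},W_j\in\F^{rb}.
\]
Output $(W_1,\ldots,W_m)$. The bounds on the time and the seed length are immediate.

Let $\Omega_j$ be the tuple consisting of the labels, $A$, the entries of $R$ in $B_1\cup\cdots\cup B_j$, and $(U_j,W_{j+1},\ldots,W_m)$. Let $\Omega_j^*$ be the same tuple with the last component replaced by an independent uniform vector. Then $\Omega_m$ and $\Omega_m^*$ have the same distribution, and step $j$ of the computation maps $\Omega_j$ to $\Omega_{j-1}$. Since $m\le K$, it suffices to show that this step maps $\Omega_j^*$ to within distance $3b^{-r/32}+K^{-\omega(1)}$ of $\Omega_{j-1}^*$.

Condition on $B_1,\ldots,B_{j-1}$ and on the entries of $R$ in these sets. Except with probability $p^{-K}$, the marginal density of these entries at their actual values is at least $p^{-K}$. The remaining entries then have a conditional density $\rho\le p^{3K}$. Each remaining block belongs to $B_j$ independently with probability $1/(2m-j+1)\le1/m$, so~\eqref{eq:share} applies to $\rho_{B_j}$.

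Now condition on the remaining labels, and assume $|B_j|\ge2rb$. Extend $A$ by independent sparse rows to a matrix $A'$ with $|B_j|$ rows. In $\Omega_j^*$, the vector $U_j$ is uniform and independent of everything else. Given $A'$, the vector $R_{B_j}-A'U_j$ therefore has density $\xi\mapsto\E_U\rho_{B_j}(\xi+A'U)$. By Lemma~\ref{lem:sparse} and~\eqref{eq:share}, its average distance from uniform is at most $3b^{-r/32}+K^{-\omega(1)}$. Its first $2rb$ entries are $(U_{j-1},W_j)$, which proves the claim.
\end{proof}

\subsection{Buffering the Updates}

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
Take the scheme of Lemma~\ref{lem:small} with error $S^{-c-1}$. We refer to its $O(1)$ tables as \emph{stages}, in the order in which they are read. A stage with at most $K$ entries is stored explicitly. Every other stage is replaced using Lemma~\ref{lem:compress}. For such a stage we store the auxiliary tables, a uniform $R\in\F^{8rmb}$, and independent extractor seeds $Y_0,\ldots,Y_\Lambda$. The main entries of scale $\ell$ are defined to be $\Ext(R,Y_\ell)$. All of this takes $O(K)$ words and determines a function $h$.

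\emph{Error.}
Fix the other stages and the auxiliary tables of this stage. The test is then a sum of $\Lambda+1$ terms, the $\ell$-th of which depends only on the main entries of scale $\ell$. As in~\cite{NZ96}, we replace uniform entries by extracted ones in the order $\ell=0,\ldots,\Lambda$.

Let $Z$ be the sum of the terms before $\ell$. It takes at most $p^K$ values. So except with probability $p^{-K}$, its value has probability at least $p^{-2K}$. Given such a value, $R$ has density at most $p^{2K}$ and is independent of $Y_\ell$. The later terms are still independent of all of these. Lemma~\ref{lem:ext} thus bounds the cost of the step. If $r$ is a large enough constant, the total error over all scales and stages is at most $S^{-c}$.

\emph{Processing the stream.}
An update passes through the stages as a record of $O(1)$ words, holding $i$, $\Delta$ and the entries it has read. At an explicit stage it reads its entry immediately. At any other stage it reads the label of the block that contains its address. If the scale is $\ell$, it joins a queue of capacity $\lceil K2^{-\ell/2}\rceil$ that is reserved for this stage and scale.

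When a queue is full, we compute $\Ext(R,Y_\ell)$ in time $O(K)$. We then give each waiting record its entry in $O(1)$ time and forward it to the next stage. Afterwards we discard the extracted array. A record that leaves the last stage knows $h(i)$ and is applied to the sketch in time $T$. At the end of the stream we serve all remaining queues, stage by stage. Since the group is abelian, the result is exactly~\eqref{eq:sketch} for the function $h$.

\emph{Space.}
The queues of a stage hold at most $\sum_{\ell\le\Lambda}\lceil K2^{-\ell/2}\rceil=O(K)$ records. Records only move forward, so each stage has at most one extracted array in memory at any time. The total space is $O(S+Kw)=O(S+w^{1+\gamma})$ bits.

\emph{Time.}
Charge the service of a full queue to its records. A record of scale $\ell$ pays $O(2^{\ell/2})$. The address that a given update requests at a stage is determined by its key and the earlier stages. It is therefore independent of the labels of this stage, and has scale $\ell$ with probability $O(2^{-\ell})$. The expected charge is $\sum_\ell O(2^{-\ell/2})=O(1)$ per update and stage. Initialization and the final service of the queues take expected time $O(K\log K)=O(S+w^{1+\gamma})$.
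\end{proof}

\section{Derandomizing CountSketch}\label{sec:cs}

A row of CountSketch adds each $x_i$, with a random sign, to a random one of $t$ counters. It estimates $x_i$ by multiplying that counter by the same sign. Let $\hat x_i$ be the median of the estimates from $k$ rows. Put $\Delta_x=\|\mathrm{tail}_t(x)\|_2/\sqrt t$, where $\mathrm{tail}_t(x)$ is $x$ without its $t$ entries of largest magnitude. We assume that $t$ is a power of two, $k$ is odd, the entries of $x$ are integers bounded by $\poly(d)$, and $w=\Theta(\log d)$.

\begin{corollary}
Suppose $\log^\gamma d\le t\le d$ for a constant $\gamma>0$, and $k\le\poly(t)$. CountSketch can be implemented in $O(kt)$ words so that, for all $x$, $i$ and $\alpha\in[0,1]$,
\[
\Pr\bigl[|\hat x_i-x_i|>\alpha\Delta_x\bigr]\le2\exp(-\Omega(\alpha^2k)).
\]
One implementation has expected amortized update time $O(k)$. Another has worst-case update and query time $k\cdot2^{O(\log^*d)}$.
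\end{corollary}
\begin{proof}
Under full randomness, the error of one row is symmetric, and its magnitude is at most $\alpha\Delta_x$ with probability $\Omega(\alpha)$ \cite[proof of Theorem~4.1]{MP14}. The counters of the row, together with $h(i)$, form a sum test of size $S=O(tw)$. Derandomize the rows independently with Theorem~\ref{thm:stream} or Theorem~\ref{thm:fast}, choosing $c$ so that $S^{-c}$ is at most a small multiple of $k^{-1/2}$. This uses $O(t)$ words per row.

If $\alpha\ge k^{-1/2}$, each row overestimates by more than $\alpha\Delta_x$ with probability at most $1/2-\Omega(\alpha)$, and the same holds for underestimates. Hoeffding's inequality gives the claim. For smaller $\alpha$, the stated bound is at least one if its constant is small enough.
\end{proof}

For comparison, the derandomization in~\cite{KPTW23} uses $O(kt+b\log_bd)$ words and has update time $O(k\log_bd)$, for a parameter $b\ge2$. Its tail bound has an additive term of $1/\poly(d)$. When $k$ and $t$ are polylogarithmic in $d$ and the space is $O(kt)$ words, this gives at best $O(\log d/\log\log d)$ time per row.

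\end{document}
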